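\documentclass[11pt,reqno]{amsart}
\usepackage[a4paper,margin=2.3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,enumitem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\allowdisplaybreaks
\newcommand{\R}{\mathbb R}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\II}{\mathrm{II}}
\newcommand{\E}{\mathscr E}
\newcommand{\D}{\mathscr D}
\newcommand{\OO}{\mathcal O}
\newcommand{\nm}[1]{\|#1\|}

\begin{document}
\title[The $L^3$ criterion for a viscous drop]{The endpoint $L^3$ blow-up criterion for the free-boundary Navier--Stokes equations with surface tension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We extend the theorem of Escauriaza, Seregin and \v Sver\'ak to a three-dimensional viscous drop with surface tension. If a smooth solution becomes singular in finite time, then either (i) the unit normal of the free surface loses equicontinuity, or (ii) the $L^3$ norm of the velocity is unbounded. No bound on the curvature, the normal velocity or the pressure is assumed, and the drop may have any topology. The same holds for the Lorentz norms $L^{3,q}$ with $q<\infty$, and equicontinuity can be weakened to small oscillation. If the normal stays equicontinuous and the velocity stays bounded in weak $L^3$, a singularity produces a nonzero mild ancient solution on the whole space.
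\end{abstract}
\keywords{Free boundary problem, Navier--Stokes equations, surface tension, blow-up criterion, critical norm, ancient solution}
\subjclass[2020]{35Q30, 35R35, 35B44, 76D45}
\maketitle

\section{Introduction}

An isolated drop of viscous incompressible liquid occupies a bounded domain $\Omega_t\subset\R^3$ with free surface $\Gamma_t=\partial\Omega_t$. Its velocity $u$ and pressure $p$ satisfy
\begin{equation}\label{NS}
\begin{cases}
D_tu=\dv S(u,p),\quad \dv u=0&\text{in }\Omega_t,\\
S(u,p)n=-\sigma Hn,\quad V=u\cdot n&\text{on }\Gamma_t.
\end{cases}
\end{equation}
Here $D_t=\partial_t+u\cdot\nabla$, $S(u,p)=2e(u)-pI$, and $e(u)$ is the symmetric gradient. On $\Gamma_t$, $n$ is the outer unit normal, $H=\dv_\Gamma n$ is the mean curvature, and $V$ is the normal speed. Density and viscosity equal one, and $\sigma>0$ is the surface tension.

The local theory of \eqref{NS} is due to Solonnikov; see also \cite{PS,SS}, and \cite{Beale} for a fluid layer. We use it in the following form \cite{Sol}. Let $\frac12<l<1$, let $\Gamma_0$ be of class $H^{5/2+l}$, and let $u_0\in H^{1+l}(\Omega_0)$ be divergence free with $e(u_0)n$ parallel to $n$ on $\Gamma_0$. Then \eqref{NS} has a unique strong solution for a short time. Solutions need not be global. The surface can touch itself, both without surface tension \cite{CCFGG,CS} and with it \cite{GG}.

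When there is no free surface, the conditions of Ladyzhenskaya, Prodi and Serrin,
\begin{equation}\label{LPS}
u\in L^r_tL^s_x,\qquad \frac2r+\frac3s=1,\qquad 3<s\le\infty,
\end{equation}
prevent blow-up. The endpoint $L^\infty_tL^3_x$ is harder, because this norm does not become small on short time intervals. It was settled in $\R^3$ by Escauriaza, Seregin and \v Sver\'ak \cite{ESS}. Their theorem was extended to fixed no-slip walls in \cite{Ser,MS} and to Lorentz spaces in \cite{Phuc}.

The criteria available for deformable boundaries ask for more.
\begin{enumerate}[label=(\roman*)]
\item For two viscous fluids with surface tension, K\"ohne, Pr\"uss and Wilke \cite{KPW} continue the solution under a uniform ball condition and the subcritical bound
\[
\sup_{t<T}\big(\nm{u(t)}_{W_r^{2-2/r}}+\nm{\Gamma_t}_{W_r^{3-2/r}}\big)<\infty,\qquad r>5.
\]
\item For a planar drop without inertia, Kampschulte, Niinikoski and Schwarzacher \cite{KNS} prove curvature estimates that hold as long as a uniform ball condition does.
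\item For a fluid bounded by a viscoelastic shell, Breit, Mensah, Schwarzacher and Su \cite{BMSS} prove regularity under \eqref{LPS} and a $C^1$ bound on the displacement. The endpoint is not included, and the energy of the shell already controls two derivatives of the boundary.
\item For inviscid capillary flows, the criteria of Julin and La Manna \cite{JL}, Luo and Zhou \cite{LZ}, and Hao, Luo and Yang \cite{HLY} involve H\"older or Sobolev norms of the normal and of the normal velocity.
\end{enumerate}

This paper proves the endpoint criterion for \eqref{NS}. The only hypothesis on the surface is that it stays uniformly $C^1$. To our knowledge, the endpoint criterion was not known for \eqref{NS} even for surfaces with bounded curvature.

\subsection{Main results}
Throughout, a \emph{solution on $[0,T)$} has $T<\infty$, is $C^\infty$ up to the boundary for $0\le t<T$, and has embedded surfaces $\Gamma_t$. We call $T$ \emph{singular} if the solution cannot be continued past $T$ as a strong solution. The geometry enters through the scale-invariant number
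\begin{equation}\label{Theta}
\Theta=\lim_{r\to0}\ \sup_{0\le t<T}\ \sup\big\{|n(x,t)-n(y,t)|:\ x,y\in\Gamma_t,\ |x-y|\le r\big\}.
\end{equation}

\begin{theorem}\label{thm1}
Let $(u,p,\Omega_t)$ solve \eqref{NS} on $[0,T)$. If $T$ is singular, then at least one of the following holds.
\begin{enumerate}[label={\rm(\arabic*)}]
\item Loss of uniform $C^1$ geometry: $\Theta>0$.
\item Blow-up of the critical norm:
\[
\limsup_{t\nearrow T}\nm{u(t)}_{L^3(\Omega_t)}=\infty.
\]
\end{enumerate}
If neither holds, then $u$ stays bounded in $H^3(\Omega_t)$. Moreover, for $t$ near $T$, $\Gamma_t$ is a normal graph over a fixed smooth surface, with height bounded in $H^4$.
\end{theorem}

\begin{remark}
Distances in \eqref{Theta} are Euclidean. Thus $\Theta=0$ means that the domains are uniformly $C^1$, and Case (1) covers self-contact, pinch-off, corners and cusps. This case cannot be removed: Giga and Gu \cite{GG} construct self-contact with bounded velocity and curvature. The theorem shows in particular that the curvature cannot blow up unless (1) or (2) occurs.
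\end{remark}

Both hypotheses can be relaxed.

\begin{theorem}\label{thm2}
Let $(u,p,\Omega_t)$ solve \eqref{NS} on $[0,T)$, and suppose that
\[
\sup_{t<T}\nm{u(t)}_{L^{3,q}(\Omega_t)}\le M.
\]
\begin{enumerate}[label={\rm(\roman*)}]
\item If $3\le q<\infty$, there is $\theta>0$, depending only on $M$ and $q$, such that $T$ is not singular whenever $\Theta\le\theta$.
\item If $q=\infty$, $\Theta=0$ and $T$ is singular, then the Navier--Stokes equations on $\R^3\times(-\infty,0)$ have a nonzero mild ancient solution that is bounded in $L^{3,\infty}(\R^3)$.
\end{enumerate}
\end{theorem}

\begin{remark}
The number $\theta$ is obtained by compactness. We do not know whether it can be chosen independently of $M$, or whether an arbitrary uniform Lipschitz bound on the domains would suffice.
\end{remark}

\subsection{Comparison with fixed-boundary and inviscid approaches}
The proof has three ingredients.
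\begin{enumerate}[label=(\roman*)]
\item \emph{An energy that dissipates curvature.} We test the equation with $D_tu$, as in \cite{Hoff,BMSS}, and compute on the moving closed surface, as in \cite{JL,HLY}. We also subtract from $u$ an elliptic lift of the boundary data, a device used for the Euler equations in \cite{LZ,HLY}. There the lift is harmonic and is controlled by hypothesis. Here it is the Stokes flow driven by $-\sigma Hn$, and no hypothesis controls it. We show that its own energy dissipates $\sigma^3\int_{\Gamma_t}H^2$.
\item \emph{A choice of blow-up times.} The proofs in \cite{ESS,Ser,MS} rely on $\varepsilon$-regularity, which we do not have at a moving $C^1$ surface. We use instead a covering lemma in time. It selects scales at which the acceleration is square integrable on every bounded backward interval.
\item \emph{Removal of the boundary.} At these scales surface tension disappears, and the surface either leaves every compact set or becomes a plane at rest. Reflection gives an ancient solution on $\R^3$, in the spirit of \cite{KNSS}. Backward uniqueness enters only through the Liouville theorem of Albritton and Barker \cite{AB}.
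\end{enumerate}

\subsection{Paper structure}
Section \ref{sec2} contains the transport formulas, the Stokes estimates and the covering lemma. Section \ref{sec3} proves Theorem \ref{thm1}, and Section \ref{sec4} proves Theorem \ref{thm2}.

\section{Auxiliary results}\label{sec2}

We write $(\nabla z)_{ij}=\partial_jz_i$, $P=I-n\otimes n$, $\nabla_\Gamma z=(\nabla z)P$, $\dv_\Gamma z=\tr\nabla_\Gamma z$ and $\II=\nabla_\Gamma n$. The norm $\nm{\cdot}_q$ is that of $L^q(\Omega)$, except that $\nm H_2$ and $\nm\II_2$ are taken on $\Gamma$. The letters $c,C$ denote absolute constants, independent of the small parameter $\delta$ below. Recall that $\int_\Gamma\dv_\Gamma z=\int_\Gamma Hz\cdot n$. The Gauss--Bonnet theorem gives
\begin{equation}\label{GB}
\nm\II_2^2=\nm H_2^2-4\pi\chi(\Gamma).
\end{equation}
Define the symmetric bilinear form
\[
Q(y,z)=\dv_\Gamma y\,\dv_\Gamma z-\tr(\nabla_\Gamma y\,\nabla_\Gamma z)+(\nabla_\Gamma y)^\top n\cdot(\nabla_\Gamma z)^\top n.
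\]

\begin{lemma}\label{transport}
If $\Omega_t$ is transported by $u$ and $z$ is smooth, then
\[
D_t\nabla z=\nabla D_tz-\nabla z\nabla u,\qquad
\frac d{dt}\int_{\Gamma_t}\dv_\Gamma z=\int_{\Gamma_t}\big(\dv_\Gamma D_tz+Q(z,u)\big).
\]
\end{lemma}
\begin{proof}
The first formula is the chain rule. With $\xi=(\nabla_\Gamma u)^\top n$ one has $D_tn=-\xi$ (see \cite[Lemma 2.1]{HLY}), so $D_tP=\xi\otimes n+n\otimes\xi$. When $\tr(\nabla zP)$ is differentiated, the two terms $\pm\xi\cdot(\nabla z)n$ cancel. This leaves
\[
D_t\dv_\Gamma z=\dv_\Gamma D_tz-\tr(\nabla_\Gamma z\nabla_\Gamma u)+(\nabla_\Gamma z)^\top n\cdot\xi.
\]
The area element contributes $\dv_\Gamma z\,\dv_\Gamma u$.
\end{proof}

Let $\delta>0$ be small. We call a bounded smooth domain \emph{$\delta$-flat} if $|n(x)-n(y)|\le\delta$ for all $x,y\in\Gamma$ with $|x-y|\le4$. Take coordinates with $0\in\Gamma$ and $n(0)=e_3$. An upward vertical segment in $B_4$ can cross $\Gamma$ only by leaving $\Omega$, so it crosses at most once. Hence $\Gamma\cap B_2$ is a single graph. After a cut-off,
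\begin{equation}\label{chart}
\Omega\cap B_1=G\cap B_1,\qquad G=\{x_3<\gamma(x')\},\qquad\gamma\in C_c^\infty(\R^2),\quad|\nabla\gamma|\le C\delta.
\end{equation}
The inhomogeneous Sobolev, trace and Korn inequalities, and Stein's extension theorem, therefore hold in $\delta$-flat domains with absolute constants.

In Lemmas \ref{local}, \ref{boundary} and \ref{interp}, $\Omega$ is $\delta$-flat, $\kappa\ge0$, and $(z,\varpi)$ is a smooth solution of
\begin{equation}\label{Stokes}
\dv S(z,\varpi)=F,\quad\dv z=0\quad\text{in }\Omega,\qquad S(z,\varpi)n=-\kappa Hn\quad\text{on }\Gamma.
\end{equation}
For every vector field $\varphi$, with no boundary condition,
\begin{equation}\label{weak}
\int_\Omega S(z,\varpi):\nabla\varphi+\int_\Omega F\cdot\varphi+\kappa\int_\Gamma\dv_\Gamma\varphi=0.
\end{equation}

\begin{lemma}\label{local}
Let $x\in\overline\Omega$, $0<r\le\frac1{40}$, $B=B_r(x)$ and $B^*=B_{20r}(x)$. Then
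\begin{multline*}
\nm{\nabla z}_{L^3(\Omega\cap B)}+\nm{\varpi-\varpi_B}_{L^3(\Omega\cap B)}\\
\le Cr^{-3/2}\nm z_{L^2(\Omega\cap B^*)}+Cr^{1/2}\nm F_{L^2(\Omega\cap B^*)}+C\kappa\Big(\delta\int_{\Gamma\cap B^*}|\II|^2\Big)^{1/3}.
\end{multline*}
Here $\varpi_B=0$ if $B_{2r}(x)$ meets $\Gamma$, and otherwise $\varpi_B$ is the mean of $\varpi$ on $B$.
\end{lemma}
\begin{proof}
If $B_{2r}(x)$ misses $\Gamma$, this is the interior Stokes estimate. Otherwise put the origin at a point of $\Gamma\cap B_{2r}(x)$ and rescale so that $3r=1$. Then $B\subset B_1$ and $B_4\subset B^*$. Volume norms below are taken on the part of the ball inside $\Omega$. Set
\[
m=\kappa\Big(\delta\int_{\Gamma\cap B_4}|\II|^2\Big)^{1/3},\qquad A=\nm z_{L^2(B_2)}+\nm F_{L^2(B_2)}+m.
\]

\emph{The surface term.} Let $\varphi$ be supported in $B_2$ and put $\tilde\varphi(x')=\varphi(x',\gamma(x'))$. There is a fixed smooth matrix function $\mathcal A$ such that
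\[
\int_\Gamma\dv_\Gamma\varphi=\int_{\R^2}\mathcal A(\nabla\gamma):\nabla\tilde\varphi=\int_{\R^2}f:\nabla\tilde\varphi.
\]
Here $f$ is $\mathcal A(\nabla\gamma)$ minus its mean on $\{|x'|<3\}$, multiplied by a cut-off supported in that disc and equal to one on $\{|x'|\le2\}$. We have $\nm f_{L^\infty}\le C\delta$, and $\nm{\nabla f}_{L^2}\le C\nm\II_{L^2(\Gamma\cap B_4)}$ by Poincar\'e's inequality. In terms of Littlewood--Paley blocks,
\[
\nm f_{\dot B^{2/3}_{3,3}}^3=\sum_j4^j\nm{f_j}_{L^3}^3\le C\nm f_{L^\infty}\nm{\nabla f}_{L^2}^2.
\]
The trace space of $\dot W^{1,3/2}$ is $\dot B^{1/3}_{3/2,3/2}$. By duality,
\begin{equation}\label{surf}
\kappa\Big|\int_\Gamma\dv_\Gamma\varphi\Big|\le Cm\nm{\nabla\varphi}_{3/2}.
\end{equation}

\emph{The $L^2$ bound.} Let $1\le s\le2$. Extend $\varpi$ from $\Omega\cap B_s$ to $B_s$ by the constant that makes its mean zero. Write the extension as $\dv\varphi$ with $\varphi\in H^1_0(B_s)$ and use \eqref{weak}. This gives
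\[
\nm\varpi_{L^2(B_s)}\le C(\nm{\nabla z}_{L^2(B_s)}+A).
\]
Next test \eqref{weak} with $\zeta^2z$, where $\zeta$ cuts off between $B_s$ and $B_{s'}$. Korn's inequality for $\zeta z$ and the pressure bound yield
\[
\nm{\nabla z}_{L^2(B_s)}^2\le\tfrac12\nm{\nabla z}_{L^2(B_{s'})}^2+C(s'-s)^{-2}A^2,\qquad1\le s<s'\le2.
\]
By the usual iteration, $\nabla z$ and $\varpi$ are bounded by $CA$ in $L^2(B_{3/2})$.

\emph{The $L^3$ bound.} Multiply $(z,\varpi)$ by a cut-off between $B_1$ and $B_{3/2}$, and flatten by $x\mapsto(x',x_3-\gamma(x'))$. Call the result $(Z,\Pi)$. The classical half-space estimate for the traction problem (\cite{ADN}, with duality and interpolation) is
\[
\nm{\nabla Z}_{L^3}+\nm\Pi_{L^3}\le C\sup_{\nm{\nabla\varphi}_{L^{3/2}}\le1}\Big|\int S(Z,\Pi):\nabla\varphi\Big|+C\nm{\dv Z}_{L^3}.
\]
The flattening contributes $C\delta$ times the left side. The cut-off, $F$ and the surface term contribute $CA$, by \eqref{surf}, the $L^2$ bound and $\nm\varphi_{L^3}\le C\nm{\nabla\varphi}_{L^{3/2}}$. The lemma follows for small $\delta$.
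\end{proof}

The second inequality of the next lemma is the source of the dissipation of curvature.

\begin{lemma}\label{boundary}
Let $L=\nm F_2+\nm z_{H^1}+\nm\varpi_{L^2(\Omega\cap\{\operatorname{dist}(\cdot,\Gamma)<1/40\})}$. Then
\[
\nm{\nabla z}_{L^2(\Gamma)}^2\le C(\kappa^2\nm H_2^2+L^2),\qquad
\int_\Gamma Q(z,z)\ge\frac{\kappa^2}8\nm H_2^2-CL^2.
\]
\end{lemma}
\begin{proof}
We use the following facts about the Stokes single layer potential on the graph $\partial G$ in \eqref{chart}. The nontangential boundary values of its gradient and pressure are the sum of a jump term and a singular integral of the density \cite{FKV,DKV}. They define bounded operators on $L^r(\R^2)$, $1<r<\infty$, which differ from those for $\gamma=0$ by at most $C_r\delta$ in norm \cite{CMM,CDM}. For $\gamma=0$, the potential with density $\psi$ has traction $\psi/2$, and its third component on the plane is $(4|D|)^{-1}\psi_3$.

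Choose $x_j\in\Gamma$ and $\zeta_j\in C_c^\infty(B_{1/40}(x_j))$, with bounded overlap and uniformly bounded derivatives, such that $\sum\zeta_j^2=1$ on $\Gamma$. Let $L_j$ be $L$ computed on $\Omega\cap B_{1/40}(x_j)$, so that $\sum L_j^2\le CL^2$.

Fix $j$, use the chart at $x_j$, and put $g=-\kappa\zeta_jH$. The pair $(Z,\Pi)=\zeta_j(z,\varpi)$ solves a Stokes system in $G$. Its force in $L^2$ and its divergence in $H^1$ are $O(L_j)$, and its traction is $gn+O(|z||\nabla\zeta_j|)$. Extend the force and the divergence to $\R^3$ with support in $B_1$, and let $(Z_0,\Pi_0)$ be their volume potential. It is $O(L_j)$ in $H^2\times H^1$ on $B_3$, and $|\nabla Z_0|+|\Pi_0|\le CL_j|x|^{-2}$ for $|x|\ge2$. Hence $\nabla Z_0$ and $\Pi_0$ are $O(L_j)$ in $L^{4/3}\cap L^2(\partial G)$.

Thus $Z-Z_0$ is a finite-energy solution of the homogeneous system, with traction $gn+O(L_j)$ in $L^{4/3}\cap L^2$. A Neumann series gives a single layer potential with the same traction and with density $\psi\in L^{4/3}\cap L^2$. It has finite energy because $L^{4/3}(\R^2)\subset\dot H^{-1/2}$. By Korn's inequality it equals $Z-Z_0$. Also $\psi=2ge_3+O(\delta\nm g_{L^2}+L_j)$ in $L^2$. With $\tilde Z(x')=Z(x',\gamma(x'))$, we obtain
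\begin{equation}\label{layer}
\nm{\nabla Z}_{L^2(\partial G)}\le C(\nm g_{L^2}+L_j),\qquad
\big\|\nabla\tilde Z_3-\tfrac12\nabla|D|^{-1}g\big\|_{L^2(\R^2)}\le C(\delta\nm g_{L^2}+L_j).
\end{equation}
Summing the first bound proves the first assertion.

In the chart,
\[
Q(Z,Z)\,dS=\big(|\nabla\tilde Z_3|^2+2\det\nabla(\tilde Z_1,\tilde Z_2)+O(\delta|\nabla Z|^2)\big)\,dx'.
\]
The determinant has integral zero, since $\tilde Z$ has compact support. For small $\delta$, \eqref{layer} gives $\int_\Gamma Q(Z,Z)\ge\frac18\nm g_{L^2(\Gamma)}^2-CL_j^2$. Finally, $\sum\zeta_j\nabla_\Gamma\zeta_j=0$, so $\sum_jQ(\zeta_jz,\zeta_jz)=Q(z,z)+O(|z|^2)$. Summing over $j$ completes the proof.
\end{proof}

The following covering lemma will be used once in space and once in time. Its proof is a dyadic counting argument of the kind found in \cite{CDDD}.

\begin{lemma}\label{cover}
Let $0\le g\in L^1(\R^d)$, $\mu>0$, and $\rho(x)=\sup\{r:r^\mu\int_{B_r(x)}g\le1\}\in(0,\infty]$. Then $\min(\rho,1)$ is $1$-Lipschitz, and
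\[
\int_{\R^d}\rho^{-d-\mu}\,dx\le C_{d,\mu}\int_{\R^d}g\,dx.
\]
\end{lemma}
\begin{proof}
The Lipschitz property follows from $B_{r-|x-y|}(y)\subset B_r(x)$. For a dyadic cube $K$ of side $\ell_K$, put $\tau_K=\ell_K^\mu\int_Kg$, and call $K$ heavy if $\tau_K>3^{-d}$. If $\rho(x)<2^{-j}$, then $x\in3K$ for a heavy cube of side $2^{-j}$. Therefore
\[
\int\rho^{-d-\mu}\le C_{d,\mu}\sum_{K\text{ heavy}}\ell_K^{-\mu}
=C_{d,\mu}\int g(y)\sum_{K\ni y,\ K\text{ heavy}}\tau_K^{-1}\,dy.
\]
Passing from a cube to its parent multiplies $\tau_K$ by at least $2^\mu$. So the inner sum is at most $3^d/(1-2^{-\mu})$.
\end{proof}

The next inequality replaces the Gagliardo--Nirenberg inequality. It requires no bound on $\nabla^2z$.

\begin{lemma}\label{interp}
For $0<\varepsilon<1$,
\[
\nm{\nabla z}_3^3\le C\big(\varepsilon\nm F_2^2+\varepsilon^{-3}\nm z_6^6+\delta\kappa^3\nm\II_2^2+|\Omega|\big).
\]
\end{lemma}
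\begin{proof}
Apply Lemma \ref{cover} with $d=\mu=3$ and $g=(\varepsilon^{-2}|F|^2+\varepsilon^{-6}|z|^6)1_\Omega$. Put $r(x)=\min(\rho(x),1)/40$. Cover $\overline\Omega$ by balls $B_j=B_{r_j}(x_j)$, with $x_j\in\overline\Omega$ and $r_j=r(x_j)$, such that the balls $\frac15B_j$ are disjoint. On $B_j^*$ we have $r_j/2\le r\le3r_j/2$, so the balls $B_j^*$ have bounded overlap. Moreover $\int_{B_j^*}g\le r_j^{-3}$. Lemma \ref{local} and H\"older's inequality give
\[
\nm{\nabla z}_{L^3(\Omega\cap B_j)}^3\le C\varepsilon^3r_j^{-3}+C\delta\kappa^3\int_{\Gamma\cap B_j^*}|\II|^2.
\]
Sum over $j$ and use $\sum r_j^{-3}\le C\int_\Omega r^{-6}\le C(\int g+|\Omega|)$.
\end{proof}

Let $\mathbb P$ be the Leray projection on $\R^3$. A \emph{mild ancient solution} is a divergence-free field $U\in L^\infty_{\rm loc}((-\infty,0);L^\infty(\R^3))$ such that
\begin{equation}\label{mild}
U(s)=e^{(s-s_0)\Delta}U(s_0)-\int_{s_0}^se^{(s-\tau)\Delta}\mathbb P\dv(U\otimes U)\,d\tau,\qquad s_0<s<0.
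\end{equation}

\begin{lemma}[Albritton--Barker]\label{liouville}
A mild ancient solution that is bounded in $L^{3,q}(\R^3)$, $3\le q<\infty$, vanishes identically.
\end{lemma}
\begin{proof}
For $q=3$ this is \cite[Theorem 1.2]{AB}. By \cite[Theorem 4.1]{AB}, the same conclusion holds under a bound in $L^{3,\infty}$ if the final value $f$ satisfies $\lambda f(\lambda\,\cdot)\to0$ in distributions as $\lambda\to\infty$. Every $f\in L^{3,q}$ with $q<\infty$ has this property, by density of $C_c^\infty$. Apply that theorem with each $s<0$ as the final time.
\end{proof}

\section{Proof of Theorem \ref{thm1}}\label{sec3}

From now on $\delta$ is a fixed, sufficiently small absolute constant. Consider a solution with $\Theta<\delta$. The scaling
\begin{equation}\label{scaling}
u\mapsto\lambda u(\lambda x,\lambda^2t),\qquad p\mapsto\lambda^2p(\lambda x,\lambda^2t),\qquad\sigma\mapsto\lambda\sigma
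\end{equation}
preserves \eqref{NS}, $\Theta$ and the $L^{3,q}$ norms. Taking $\lambda$ small, we may assume that
\begin{equation}\label{normal}
\text{every $\Omega_t$ is $\delta$-flat, and }\sigma\le\delta.
\end{equation}
Constants $C_*$ may depend on this normalized solution, but not on $t<T$. The volume and $\chi(\Gamma_t)$ are conserved, and
\[
\frac d{dt}\Big(\frac12\nm u_2^2+\sigma|\Gamma_t|\Big)=-2\nm{e(u)}_2^2.
\]
By Korn's inequality,
\begin{equation}\label{basic}
\sup_{t<T}(\nm u_2+|\Gamma_t|)+\int_0^T\nm u_{H^1}^2\,dt\le C_*.
\end{equation}

Put $a=D_tu$. At each time let $(w,\pi)$ be the solution of
\begin{equation}\label{w}
\dv S(w,\pi)=w,\quad\dv w=0\quad\text{in }\Omega_t,\qquad S(w,\pi)n=-\sigma Hn\quad\text{on }\Gamma_t.
\end{equation}
It exists by the Lax--Milgram theorem and is smooth in $(x,t)$. Let $v=u-w$. Then $(u,p)$, $(w,\pi)$ and $(v,p-\pi)$ solve \eqref{Stokes} with $(F,\kappa)$ equal to $(a,\sigma)$, $(w,\sigma)$ and $(a-w,0)$, respectively. Define
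\[
[z]^2=\nm{e(z)}_2^2+\tfrac12\nm z_2^2,\qquad\E=[v]^2+[w]^2,\qquad\D=\nm a_2^2+\sigma^3\nm\II_2^2.
\]

\begin{proposition}\label{energy}
Under \eqref{normal}, there is an absolute constant $C_0$ such that
\begin{equation}\label{main}
\E(t)+\int_0^t\D\,d\tau\le C_0\int_0^t\nm u_6^6\,d\tau+C_*,\qquad0\le t<T.
\end{equation}
\end{proposition}
\begin{proof}
\emph{Step 1: the identity.} Since $D_t\nabla u=\nabla a-(\nabla u)^2$ is trace free,
\[
\frac d{dt}\nm{e(u)}_2^2=\int_{\Omega_t}S(u,p):\big(\nabla a-(\nabla u)^2\big).
\]
Take $\varphi=a$ in \eqref{weak} for $u$ and use Lemma \ref{transport}. This gives
\begin{equation}\label{id1}
\frac d{dt}\Big([u]^2+\sigma\int_{\Gamma_t}\dv_\Gamma u\Big)=-\nm a_2^2+\int_{\Omega_t}\big(u\cdot a-S(u,p):(\nabla u)^2\big)+\sigma\int_{\Gamma_t}Q(u,u).
\end{equation}
Testing \eqref{w} with $w$ gives $-[w]^2=[w]^2+\sigma\int_{\Gamma_t}\dv_\Gamma w$. Differentiate the right side in the same way. The terms containing $D_tw$ cancel, by \eqref{weak} for $w$ with $\varphi=D_tw$. Hence
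\begin{equation}\label{id2}
\frac d{dt}[w]^2=\int_{\Omega_t}S(w,\pi):(\nabla w\nabla u)-\sigma\int_{\Gamma_t}Q(w,u).
\end{equation}
Testing \eqref{w} with $u$ shows that $\E=[u]^2+\sigma\int_{\Gamma_t}\dv_\Gamma u+2[w]^2$. Also $Q(u,u)-2Q(w,u)=Q(v,v)-Q(w,w)$. Adding \eqref{id1} and twice \eqref{id2}, we find
\begin{multline}\label{id}
\E'+\nm a_2^2+\sigma\int_{\Gamma_t}Q(w,w)=\sigma\int_{\Gamma_t}Q(v,v)\\
+\int_{\Omega_t}\big(u\cdot a-S(u,p):(\nabla u)^2+2S(w,\pi):(\nabla w\nabla u)\big).
\end{multline}

\emph{Step 2: bounds on $w$.} The functional $\varphi\mapsto\int_\Gamma\dv_\Gamma\varphi$ has norm $\nm H_2$ on $L^2(\Gamma)$, and norm at most $C_*$ on $H^1(\Gamma)$. Its norm on $H^{1/2}(\Gamma)$ is thus at most $C_*\nm H_2^{1/2}$. Testing \eqref{w} with $w$ and with $\nabla\Delta^{-1}(1_\Omega\pi)$ gives
\begin{equation}\label{w2}
\nm w_{H^1}+\nm\pi_2\le C_*\nm H_2^{1/2}.
\end{equation}
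Summing Lemma \ref{local} over balls of radius $1/40$, we deduce
\begin{equation}\label{w3}
\nm{\nabla w}_3^3+\nm\pi_3^3\le C\delta\sigma^3\nm\II_2^2+C_*\nm H_2^{3/2}.
\end{equation}

\emph{Step 3: the boundary terms.} Lemma \ref{boundary}, \eqref{w2} and \eqref{GB} give
\begin{equation}\label{Qw}
\sigma\int_{\Gamma_t}Q(w,w)\ge\tfrac1{10}\sigma^3\nm\II_2^2-C_*.
\end{equation}
For $v$ we have $\kappa=0$. By Lemma \ref{local}, the $L^2$ norm of $p-\pi$ within distance $1/40$ of $\Gamma_t$ is at most $C(\nm v_2+\nm{a-w}_2)$. So Lemma \ref{boundary} yields
\begin{equation}\label{Qv}
\sigma\int_{\Gamma_t}|Q(v,v)|\le C\sigma\nm a_2^2+C_*(\nm u_{H^1}^2+\nm H_2).
\end{equation}

\emph{Step 4: the cubic terms.} H\"older's inequality in $L^3$ handles every cubic term of \eqref{id} except $\int(p-\pi)\tr(\nabla u)^2$. For this one, let $\tilde u$ be the Stein extension of $u$ and set
\[
\psi=\nabla\Delta^{-1}\dv(\tilde u\cdot\nabla\tilde u-\tilde u\dv\tilde u)=\nabla\Delta^{-1}\big(\tr(\nabla\tilde u)^2-(\dv\tilde u)^2\big).
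\]
Then $\dv\psi=\tr(\nabla u)^2$ in $\Omega_t$. The two formulas give $\nm\psi_2\le C\nm u_6\nm u_{W^{1,3}}$ and $\nm{\nabla\psi}_{3/2}\le C\nm u_{W^{1,3}}^2$. By \eqref{weak} for $v$,
\begin{align*}
\Big|\int_{\Omega_t}(p-\pi)\tr(\nabla u)^2\Big|&=\Big|\int_{\Omega_t}\big(2e(v):\nabla\psi+(a-w)\cdot\psi\big)\Big|\\
&\le\tfrac14\nm a_2^2+C\big(\nm w_2^2+\nm{\nabla w}_3^3+\nm u_{W^{1,3}}^3+\nm u_6^6\big).
\end{align*}
Insert this and \eqref{w2}--\eqref{Qv} in \eqref{id}. Powers of $\nm H_2$ below the second are absorbed by Young's inequality, and $\nm u_3^3\le\nm u_6^6+|\Omega_t|$. Since $\sigma\le\delta$ is small,
\[
\E'+c\D\le C(\nm{\nabla u}_3^3+\nm u_6^6)+C_*(1+\nm u_{H^1}^2).
\]
Lemma \ref{interp}, with a small absolute $\varepsilon$, absorbs $\nm{\nabla u}_3^3$. Integrating and using \eqref{basic} proves \eqref{main}.
\end{proof}

The next proposition shows that the integral on the right of \eqref{main} controls the solution.

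\begin{proposition}\label{continue}
Assume \eqref{normal} and $\int_0^T\nm u_6^6\,dt<\infty$. Then the $H^3$ and $H^4$ bounds of Theorem \ref{thm1} hold, and $T$ is not singular.
\end{proposition}
\begin{proof}
By \eqref{main}, $u$, $v$ and $w$ are bounded in $H^1$, and $\alpha:=1+\nm a_2$ belongs to $L^2(0,T)$.

\emph{Step 1: a fixed domain.} The symmetric difference of $\Omega_t$ and $\Omega_s$ has volume at most $|\int_s^t\int_{\Gamma_\tau}|u||\le C_*|t-s|$. By flatness, the Hausdorff distance between $\Gamma_t$ and $\Gamma_s$ tends to zero with $t-s$, uniformly. Fix $t_0$ close to $T$. Mollify $1_{\Omega_{t_0}}$ at scale $1/4$, and let $\OO$ be the set where the result exceeds $1/2$.

In the charts \eqref{chart}, $\Sigma=\partial\OO$ is locally a graph with $C^m$ norm at most $C_m\delta$ for every $m$. Consequently the leading constants in elliptic, trace, product and interpolation estimates on $\OO$ and $\Sigma$ are absolute. Let $\nu$ be the outer normal of $\Sigma$. For $t_0\le t<T$,
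\[
\Gamma_t=\{y+h(y,t)\nu(y):y\in\Sigma\},\qquad\nm h_{W^{1,\infty}(\Sigma)}\le C\delta.
\]
Write $|f|_s=\nm f_{H^s(\Sigma)}$. Extend $h\nu$ to a field $\Psi$ on $\OO$, by mollifying in boundary charts at the scale of the distance to $\Sigma$. Then
\[
\nm\Psi_{W^{1,\infty}}\le C\delta,\qquad\nm\Psi_{H^{s+1/2}}\le C|h|_s\quad(1\le s\le5).
\]
So $\Phi=\mathrm{id}+\Psi$ is a diffeomorphism from $\OO$ onto $\Omega_t$. We write $\hat z=z\circ\Phi$.

Under $\Phi$, problem \eqref{Stokes} becomes the same problem on $\OO$ with three changes. First, the force is $\hat F\det\nabla\Phi$. Second, the stress and the divergence contain additional terms $BX$, where $X=(\nabla\hat z,\hat\varpi)$ and $B$ is a smooth function of $\nabla\Psi$ vanishing at zero. Third, the surface force is $\kappa g$, where $g$ is the divergence on $\Sigma$ of a smooth function of $(y,h,\nabla h)$. The linearization of $g$ has principal part $(\Delta_\Sigma h)\nu$. By Moser's estimates, for $k\in\{1,2,3\}$ and $q=2k+2$,
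\begin{equation}\label{g}
\begin{gathered}
|g-(\Delta_\Sigma h)\nu|_{k-1/2}\le C\delta|h|_{k+3/2}+C_*(1+|h|_{k+1/2}),\\
\nm g_{W^{-1/q,q}(\Sigma)}\le C\nm h_{W^{2-1/q,q}(\Sigma)}+C_*.
\end{gathered}
\end{equation}

\emph{Step 2: elliptic estimates.} In Steps 2 and 3 we fix $k\in\{1,2,3\}$ and assume that $|h|_k$ is bounded. This is automatic for $k=1$. Put $Z=1+|h|_{k+3/2}$, and write $o(Z)$ for any quantity bounded by $C_*Z^\vartheta$ with $\vartheta<1$.

As in Lemma \ref{local}, Littlewood--Paley interpolation gives $\nm h_{W^{2-1/q,q}}^q\le C\delta^{q-2}Z^2$. Interpolation with $|h|_1$ bounds the right side of \eqref{w2} by $C_*Z^{1/(2k+1)}$. In the $W^{1,q}$ estimate for the traction problem on $\OO$, the terms $BX$ are absorbed because $|B|\le C\delta$. Therefore
\begin{align}
\nm{\hat w}_{W^{1,q}}+\nm{\hat\pi}_{L^q}&\le C\sigma\delta^{\frac k{k+1}}Z^{\frac1{k+1}}+C_*Z^{\frac1{2k+1}},\label{wq}\\
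\nm{\hat v}_{W^{1,6}}+\nm{\hat p-\hat\pi}_{L^6}&\le C_*\alpha.\label{v6}
\end{align}
In \eqref{v6}, the $L^2$ norm of the pressure is first estimated as in \eqref{w2}.

For the $H^{k+1}$ estimates we use the product inequality
\[
\nm{BX}_{H^k}\le C\delta\nm X_{H^k}+C\nm B_{W^{k,r_1}}\nm X_{L^{r_2}},\qquad\frac1{r_1}+\frac1{r_2}=\frac12.
\]
For $w$ take $(r_1,r_2)=(q/k,q)$. The Gagliardo--Nirenberg inequality gives $\nm B_{W^{k,q/k}}\le C\delta^{1/(k+1)}Z^{k/(k+1)}$. By \eqref{wq}, the last product is at most $C\delta\sigma Z+o(Z)$. For $v$ take $(r_1,r_2)=(3,6)$, and note that $\nm B_{W^{k,3}}\le C|h|_{k+1}$. Since $|h|_k$ is bounded, multiplication by $\det\nabla\Phi$ is bounded on $H^{k-1}$. We obtain
\begin{align}
\nm{\hat w}_{H^{k+1}}+\nm{\hat\pi}_{H^k}&\le C\sigma Z+o(Z),\label{wk}\\
\nm{\hat v}_{H^{k+1}}+\nm{\hat p-\hat\pi}_{H^k}&\le C_*\big(\nm{\hat a}_{H^{k-1}}+\alpha(1+|h|_{k+1})\big).\label{vk}
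\end{align}
We have used that $\nm{\hat w}_{H^{k-1}}$ is bounded. For $k=3$ this follows from \eqref{wk} with $k=1$.

For a function $f$ on $\Sigma$, let $\mathcal Nf=z\cdot\nu$, where $\dv S(z,\varpi)=z$ and $\dv z=0$ in $\OO$, and $S(z,\varpi)\nu=f\nu$ on $\Sigma$. This Neumann-to-Dirichlet map of an elliptic boundary problem is a classical pseudodifferential operator of order $-1$. Its principal symbol is $(2|\xi|)^{-1}$, by the half-space formula in the proof of Lemma \ref{boundary}. Subtract from $\hat w$ the solution with $f=\sigma\Delta_\Sigma h$. By \eqref{g}, \eqref{wk} and the product inequality, the data for the difference have size $C\delta\sigma Z+o(Z)$. Hence
\begin{equation}\label{para}
|\hat w\cdot\nu-\sigma\mathcal N\Delta_\Sigma h|_{k+1/2}\le C\delta\sigma Z+o(Z).
\end{equation}

\emph{Step 3: the height.} Let $\alpha_1=\alpha$, let $\alpha_k=\alpha+\nm{\hat u}_{H^2}$ for $k\ge2$, and put
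\[
W=\nm{\hat a}_{H^{k-1}}+\alpha_k(1+|h|_{k+1}).
\]
We claim that
\begin{equation}\label{height}
\frac d{dt}|h|_{k+1}^2+c\sigma|h|_{k+3/2}^2\le C_*W^2.
\end{equation}
The kinematic condition reads
\[
\partial_th+b\cdot\nabla h=\hat u\cdot\nu,\qquad b=(I+h\II_\Sigma)^{-1}(I-\nu\otimes\nu)\hat u.
\]
Take its $H^{k+1}(\Sigma)$ inner product with $h$. G\aa rding's inequality, \eqref{para} and \eqref{vk} give
\begin{equation}\label{garding}
(\hat u\cdot\nu,h)_{k+1}\le\big(-c\sigma Z+C\delta\sigma Z+o(Z)+C_*W\big)Z.
\end{equation}
By \eqref{wk} and \eqref{vk}, $\beta:=|b|_{k+1/2}\le C\sigma Z+o(Z)+C_*W$.

In the transport term, integrate by parts where $k+2$ derivatives fall on $h$. Where $k+1$ derivatives fall on $b$, use the paraproduct bound $|\nabla h\,\nabla^{k+1}h|_{1/2}\le C\delta Z$. With $|\nabla^{\le j}f|=\sum_{i\le j}|\nabla^if|$, we get
\[
|(b\cdot\nabla h,h)_{k+1}|\le C\delta\beta Z+C\sum_{j=1}^kI_j,\qquad
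I_j=\int_\Sigma|\nabla^{\le j}b|\,|\nabla^{\le k+2-j}h|\,|\nabla^{\le k+1}h|.
\]

Suppose $k=1$. Interpolation on $\Sigma$ gives
\[
\nm h_{W^{2,3}}^3\le C\delta Z^2,\qquad\nm h_{W^{2,8/3}}^2\le|h|_2^{1/2}\nm h_{W^{2,3}}^{3/2}\le C|h|_2^{1/2}Z.
\]
We also have the trace inequalities
\[
\nm f_{L^3(\Sigma)}^3\le C\nm f_{L^4(\OO)}^2\nm f_{H^1(\OO)},\qquad
\nm f_{L^4(\Sigma)}^4\le C\nm f_{L^6(\OO)}^3\nm f_{H^1(\OO)}.
\]
With \eqref{wq}--\eqref{vk}, they yield
\[
\nm{\hat w}_{W^{1,3}(\Sigma)}^3\le C\delta\sigma^3Z^2+o(Z)Z,\qquad
\nm{\hat v}_{W^{1,4}(\Sigma)}\le C_*\alpha(1+|h|_2)^{1/4}.
\]
Consequently
\[
I_1\le C\nm{\hat w}_{W^{1,3}(\Sigma)}\nm h_{W^{2,3}}^2+C\nm{\hat v}_{W^{1,4}(\Sigma)}\nm h_{W^{2,8/3}}^2\le\big(C\delta\sigma Z+o(Z)+C_*W\big)Z.
\]

Suppose $k\ge2$. Then $|h|_2\le C_*$ and $|b|_{3/2}\le C_*\alpha_k$. Since $H^{1/2}(\Sigma)\subset L^4$, we have $I_1\le C|b|_{3/2}|h|_{k+1}Z\le C_*WZ$. For $2\le j\le k$ put $\vartheta=(j-\frac32)/(k-1)\in(0,1)$. Then
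\[
I_j\le C|b|_j|h|_{k+5/2-j}Z\le C(|b|_{3/2}|h|_{k+1})^{1-\vartheta}(\beta|h|_2)^\vartheta Z\le(\delta\beta+C_*W)Z.
\]
In both cases the transport term is absorbed by \eqref{garding}, and Young's inequality gives \eqref{height}.

\emph{Step 4: the first two levels.} Time integrability now refers to $(t_0,T)$. Gr\"onwall's inequality in \eqref{height} with $k=1$, followed by \eqref{wk} and \eqref{vk}, gives
\begin{equation}\label{level1}
h\in L^\infty H^2\cap L^2H^{5/2},\qquad\hat u\in L^2H^2.
\end{equation}
Write $\dot a=D_ta$, $\dot p=D_tp$ and $Y=(\nabla u,p)$. Differentiate \eqref{weak} for $u$, using test fields transported by the flow. For every $\varphi$ we obtain
\begin{equation}\label{diff}
\int_{\Omega_t}\big(\dot a\cdot\varphi+(S(a,\dot p)+R):\nabla\varphi\big)+\sigma\int_{\Gamma_t}Q(\varphi,u)=0,\qquad\dv a=\tr(\nabla u)^2,
\end{equation}
where $R$ is bilinear in $Y$ and $\nabla u$ with constant coefficients. On $\Sigma$ the surface term has the form $\int_\Sigma\nabla_\Sigma\hat\varphi:\mathcal A(y,\nabla\Psi)\nabla\hat u$, with $\mathcal A$ smooth. Since $\nabla^2\Psi$ is bounded in $L^3$, the trace theorem gives
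\begin{equation}\label{Qdual}
\Big|\int_{\Gamma_t}Q(\varphi,u)\Big|\le C_*\nm\varphi_{H^1}\nm{\hat u}_{H^2}.
\end{equation}

Take $\varphi=a$ and move $D_t$ off the pressure:
\[
\frac d{dt}\Big(\frac12\nm a_2^2-\int_{\Omega_t}p\tr(\nabla u)^2\Big)+2\nm{e(a)}_2^2\le C_*\big(\nm Y_4^2+\nm{\hat u}_{H^2}\big)\nm a_{H^1}+C\nm Y_4^4.
\]
By \eqref{wq} with $k=1$ and \eqref{v6}, $\nm Y_4^4\le C_*(|h|_{5/2}^2+\alpha^4)$. By \eqref{w3} and \eqref{level1}, $\nabla w$ and $\pi$ are bounded in $L^3$. Interpolating for $\nabla v$ between $L^2$ and $L^6$, we get $\nm{\nabla u}_3\le C_*\alpha^{1/2}$. Thus the correction term is of lower order:
\[
\Big|\int_{\Omega_t}p\tr(\nabla u)^2\Big|\le\nm\pi_3\nm{\nabla u}_3^2+\nm{p-\pi}_6\nm{\nabla u}_2\nm{\nabla u}_3\le C_*\alpha^{3/2}.
\]
Since $\alpha^2$ is integrable, Korn's and Gr\"onwall's inequalities give $a\in L^\infty L^2\cap L^2H^1$. Now \eqref{height} applies with $k=2$. Together with \eqref{wk} and \eqref{vk}, it gives
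\begin{equation}\label{level2}
h\in L^\infty H^3\cap L^2H^{7/2},\qquad Y\in L^\infty H^1\cap L^2H^2.
\end{equation}

\emph{Step 5: the last level.} Put $K=1+\nm Y_{H^2}+\nm a_{H^1}\in L^2(t_0,T)$. By \eqref{level2}, each of
\[
\nm Y_\infty,\qquad\nm R_{H^1},\qquad\nm{\dv a}_{H^1},\qquad|\mathcal A\nabla\hat u|_{3/2}
\]
is at most $C_*K$, and $\nabla B$ is bounded in $L^6$. The $H^2$ estimate for \eqref{diff} therefore reads
\[
\nm a_{H^2}+\nm{\dot p}_{H^1}\le C_*(\nm{\dot a}_2+K).
\]
Take $\varphi=\dot a$ in \eqref{diff} and write $\nabla\dot a=D_t\nabla a+\nabla a\nabla u$. We have
\[
|\dv\dot a|\le C|Y|(|\nabla a|+|Y|^2),\qquad|D_tR|\le C|Y|(|\nabla a|+|\dot p|+|Y|^2).
\]
Moreover, $\int_{\Gamma_t}Q(\dot a,u)$ differs from $\frac d{dt}\int_{\Gamma_t}Q(a,u)$ by at most
\[
C\int_{\Gamma_t}(|\nabla a|^2+|\nabla u|^4)\le C\nm{\nabla a}_2\nm a_{H^2}+C_*.
\]
As $\nm Y_6$ is bounded, it follows that
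\[
\frac d{dt}\Big(\nm{e(a)}_2^2+\int_{\Omega_t}R:\nabla a+\sigma\int_{\Gamma_t}Q(a,u)\Big)+\nm{\dot a}_2^2\le C_*K(1+\nm{\nabla a}_2)(\nm{\dot a}_2+K).
\]
The two corrections on the left are at most $C_*(1+\nm{\nabla a}_2)$, by \eqref{level2} and \eqref{Qdual}. Gr\"onwall's inequality gives $a\in L^\infty H^1\cap L^2H^2$. Then \eqref{height} with $k=3$ gives $h\in L^\infty H^4$. Finally, \eqref{wk} and \eqref{vk} with $k=2$ give $\hat u\in L^\infty H^3$, and hence $u\in L^\infty H^3$.

The derivatives $\partial_th$ and $\partial_t\hat u$ are bounded in $L^2$. So $(\hat u,h)$ has a limit in $H^3\times H^4$ as $t\nearrow T$, with strong convergence in all lower norms. The limit surface is embedded, and the compatibility conditions pass to the limit. Solonnikov's theorem continues the solution past $T$.
\end{proof}

It remains to rule out divergence of $\int_0^T\nm u_6^6\,dt$. We work with a sequence of solutions, since this form is needed in Section \ref{sec4}.

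\begin{proposition}\label{blowup}
Let $3\le q\le\infty$. Suppose there are solutions $u^{(i)}$ on $[0,T_i)$, with arbitrary positive surface tensions, such that
\[
\Theta_i\to0,\qquad\sup_i\sup_{t<T_i}\nm{u^{(i)}(t)}_{L^{3,q}}\le M,\qquad\int_0^{T_i}\nm{u^{(i)}}_6^6\,dt=\infty.
\]
Then there is a nonzero mild ancient solution that is bounded in $L^{3,q}(\R^3)$.
\end{proposition}
\begin{proof}
\emph{Step 1: choice of times.} Fix a large $i$, drop the index, and arrange \eqref{normal}. Put $N(t)=\nm{u(t)}_6^6$. We claim that there are an absolute constant $\Lambda$ and times $t$, with $N(t)$ arbitrarily large, such that $\lambda=N(t)^{-1/3}$ satisfies
\begin{equation}\label{good}
\lambda^3\D(t)\le\Lambda,\qquad\lambda\int_{\max(0,\,t-2^j\lambda^2)}^t\D\,d\tau\le\Lambda2^{3j/2}\quad\text{for all integers }j\ge0.
\end{equation}

For $t_1<T$ let $J=\int_0^{t_1}N\,dt$. Then $J\to\infty$ as $t_1\nearrow T$. By \eqref{main}, $\int_0^{t_1}\D\le2C_0J$ for $t_1$ near $T$. We measure subsets of $(0,t_1)$ by $N\,dt$. The set $\{N\le N_0\}$ has measure at most $N_0T$. The set $\{\D>\Lambda N\}$ has measure at most $2C_0J/\Lambda$.

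Let $\rho_j$ be given by Lemma \ref{cover} with $d=1$, $\mu=\frac12$ and $g=(\Lambda4^j)^{-1}\D1_{(0,t_1)}$. On $\{\rho_j<2^jN^{-2/3}\}$ we have $N<2^{3j/2}\rho_j^{-3/2}$. This set therefore has measure at most
\[
2^{3j/2}\int\rho_j^{-3/2}\,dt\le C2^{-j/2}C_0J/\Lambda.
\]
Choose $\Lambda$ large. For any $N_0$, all these sets together have measure less than $J$ once $t_1$ is close to $T$. Any time outside them has $N>N_0$ and satisfies \eqref{good}.

\emph{Step 2: rescaling.} For each $i$ choose such a time $t_i$, with scale $\lambda_i$, and set
\[
u_i(y,s)=\lambda_iu^{(i)}(x_i+\lambda_iy,\,t_i+\lambda_i^2s),\qquad s\le0.
\]
The point $x_i$ is fixed below. Denote the rescaled objects by $\Omega^i_s$, $\Gamma^i_s$, $\sigma_i$, $a_i$ and $\D_i$. Since $\lambda_i$ can be as small as we wish, we can arrange that $\sigma_i\to0$ and that the time intervals exhaust $(-\infty,0]$. We can also arrange that the normal oscillates by at most $\Theta_i+1/i$ over distances up to $i$. Under \eqref{scaling}, both $N$ and $\D$ are multiplied by $\lambda^3$. Thus, for every $L\ge1$ and all large $i$,
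\begin{equation}\label{scaled}
\nm{u_i(0)}_6=1,\qquad\D_i(0)\le\Lambda,\qquad\int_{-L}^0\D_i\,ds\le C\Lambda L^{3/2}.
\end{equation}

Since $L^{3,q}\subset L^2+L^4$, the $L^2$ norms of $u_i(s)$ on lattice balls of fixed radius are bounded in $\ell^4$. Lemma \ref{local} with $r=1/40$ then gives
\begin{equation}\label{amalgam}
\sum_{\ell\in\mathbb Z^3}\nm{u_i(s)}_{W^{1,3}(\Omega^i_s\cap B_3(\ell))}^4\le C_M\big(1+\D_i(s)^2\big).
\end{equation}
At $s=0$, Sobolev's inequality and \eqref{scaled} imply
\[
1=\nm{u_i(0)}_6^6\le C_M\sup_\ell\nm{u_i(0)}_{L^6(\Omega^i_0\cap B_1(\ell))}^2.
\]
We may therefore choose $x_i$ so that
\begin{equation}\label{nonzero}
\nm{u_i(0)}_{L^6(\Omega^i_0\cap B_1)}\ge c_M>0.
\end{equation}

\emph{Step 3: the limit domain is at rest.} Let $\chi_i=1_{\Omega^i_s}$ and $m_i=\chi_iu_i$. In distributions on $\R^3$,
\begin{equation}\label{cons}
\partial_s\chi_i+\dv m_i=0,\qquad\partial_sm_i+\dv(m_i\otimes m_i)=\chi_ia_i.
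\end{equation}
By \eqref{scaled} and the Lorentz bound, $\chi_i$ and $m_i$ are equicontinuous in $s$ with values in distributions. Along a subsequence they converge, locally uniformly in $s\le0$, to weakly continuous limits $\chi$ and $m$.

By flatness, each $\chi(s)$ is the indicator of $\R^3$, of a half-space, or of the empty set. Since $\int_{B_R}|m_i|\le CMR^2$, the first equation in \eqref{cons} gives
\[
\Big|\int(\chi(s)-\chi(0))\,\phi(y/R)\,dy\Big|\le C_\phi M|s|R,\qquad\phi\in C_c^\infty(\R^3).
\]
For two different sets of this kind and a suitable $\phi$, the left side would grow at least like $R^2$. Hence $\chi=1_G$ for a fixed open set $G$, and $\dv m=0$. Flatness also turns this convergence into local Hausdorff convergence of the boundaries, uniformly for bounded $s$.

By \eqref{amalgam} and the compact embedding of $W^{1,3}$ in $L^6$, $m_i(0)\to m(0)$ in $L^6_{\rm loc}$. So $m(0)\ne0$ by \eqref{nonzero}, and $G$ is not empty.

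\emph{Step 4: the limit equation.} By \eqref{scaled}, \eqref{amalgam} and the trace inequality, $m_i$ is locally bounded in $L^2_sBV_y$. The Aubin--Lions lemma and \eqref{cons} give $m_i\to m$ in $L^1_{\rm loc}$. The Lorentz bound improves this to $L^2_{\rm loc}$. After a further extraction, $\chi_ia_i\rightharpoonup A$ in $L^2(\R^3\times(-L,0))$ for every $L$. Also $m|_G$ is locally in $L^2_sW^{1,3}_y$ up to $\partial G$, and $\chi_i\nabla u_i$ converges weakly to $1_G\nabla(m|_G)$.

Test \eqref{weak} for $u_i$ with a divergence-free $\varphi\in C_c^\infty(\R^3\times(-\infty,0))$. The surface term is $O(\sigma_i)$, because the surfaces have locally bounded area. In the limit,
\begin{equation}\label{limit}
\partial_sm+\dv(m\otimes m)=A,\qquad\int\!\!\int_G\big(A\cdot\varphi+2e(m):\nabla\varphi\big)\,dy\,ds=0.
\end{equation}

If $G=\R^3$, put $U=m$ and $\bar A=A$. Otherwise take coordinates with $G=\{y_3<0\}$, let $\mathcal R=\operatorname{diag}(1,1,-1)$, and put
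\[
U(y,s)=m(y,s)+\mathcal Rm(\mathcal Ry,s),\qquad\bar A(y,s)=A(y,s)+\mathcal RA(\mathcal Ry,s).
\]
Since $\dv m=0$ on $\R^3$, the trace of $m_3$ on $\partial G$ vanishes. Thus $U$ has no jump across $\partial G$. Adding \eqref{limit} to its reflection shows that $(U,\bar A)$ satisfies \eqref{limit} with $G=\R^3$.

In both cases $U$ is divergence free, weakly continuous, bounded in $L^{3,q}(\R^3)$, and nonzero for $s$ near $0$. The second identity in \eqref{limit} says that $\Delta U-\mathbb P\bar A$ is curl free. It is also divergence free, hence harmonic. Since $U\in L^{3,\infty}$ and $\bar A\in L^2$, it vanishes. Applying $\mathbb P$ to the first identity gives
\[
\partial_sU-\Delta U+\mathbb P\dv(U\otimes U)=0.
\]
Uniqueness for the heat equation then gives \eqref{mild}.

Finally, Bernstein's inequality gives $\nm U_{L^\infty}\le CM^{1/3}\nm{\Delta U}_{L^2}^{2/3}$. Since $\Delta U=\mathbb P\bar A$, the function $s\mapsto\nm{U(s)}_{L^\infty}$ is locally in $L^3$. By \eqref{mild},
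\[
\nm{U(s)}_{L^\infty}\le CM(s-s_0)^{-1/2}+C\int_{s_0}^s(s-\tau)^{-1/2}\nm{U(\tau)}_{L^\infty}^2\,d\tau.
\]
One application of this inequality puts that function in $L^6_{\rm loc}$, and a second puts it in $L^\infty_{\rm loc}$. So $U$ is a mild ancient solution.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm1}]
Suppose that $\Theta=0$ and that $u$ is bounded in $L^3$. If $\int_0^T\nm u_6^6\,dt$ were infinite, Proposition \ref{blowup} would apply to the constant sequence $u^{(i)}=u$ with $q=3$. Its conclusion contradicts Lemma \ref{liouville}. Hence the integral is finite. After the rescaling \eqref{normal}, Proposition \ref{continue} gives the stated bounds and shows that $T$ is not singular.
\end{proof}

\section{Proof of Theorem \ref{thm2}}\label{sec4}

By Proposition \ref{continue} and scaling, every solution with $\Theta<\delta$ and singular time $T$ satisfies
\begin{equation}\label{diverge}
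\int_0^T\nm u_6^6\,dt=\infty.
\end{equation}

\begin{proof}[Proof of Theorem \ref{thm2}]
Suppose that (i) fails for some $M$ and some $q<\infty$. Then there are solutions $u^{(i)}$ with singular times $T_i$, with $\Theta_i\le1/i$, and with $L^{3,q}$ norms at most $M$. For large $i$ they satisfy \eqref{diverge}. Proposition \ref{blowup} gives a nonzero mild ancient solution bounded in $L^{3,q}$, contrary to Lemma \ref{liouville}.

Under the hypotheses of (ii), the solution itself satisfies \eqref{diverge}. Proposition \ref{blowup}, applied to the constant sequence with $q=\infty$, gives the required ancient solution.
\end{proof}

\end{document}
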